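\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,enumitem,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{runningexample}{Running Example}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\sA}{\mathsf{A}}\newcommand{\sC}{\mathsf{C}}\newcommand{\sD}{\mathsf{D}}
\newcommand{\sF}{\mathsf{F}}\newcommand{\sH}{\mathsf{H}}\newcommand{\sK}{\mathsf{K}}
\newcommand{\sT}{\mathsf{T}}\newcommand{\sU}{\mathsf{U}}\newcommand{\sV}{\mathsf{V}}
\newcommand{\sW}{\mathsf{W}}\newcommand{\hU}{\widehat{\sU}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bS}{\mathbb{S}}\newcommand{\bM}{\mathbb{M}}
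\newcommand{\tG}{\widetilde{\Gamma}}\newcommand{\tL}{\widetilde{\Lambda}}
\newcommand{\Lten}{\otimes^{\mathbf L}}
\DeclareMathOperator{\Hom}{\mathsf{Hom}}\DeclareMathOperator{\RHom}{\mathbf{R}\mathsf{Hom}}
\DeclareMathOperator{\End}{\mathsf{End}}\DeclareMathOperator{\per}{\mathsf{per}}
\DeclareMathOperator{\thick}{\mathsf{thick}}\DeclareMathOperator{\md}{\mathsf{mod}}
\DeclareMathOperator{\Stab}{\mathsf{Stab}}\DeclareMathOperator{\Aut}{\mathsf{Aut}}
\DeclareMathOperator{\Quad}{\mathsf{Quad}}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\begin{document}

\title[t-structures and stability conditions for quivers with potential]{Bounded t-structures and stability conditions for Jacobi-finite quivers with potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, up to autoequivalence, the bounded t-structures on the $3$-Calabi--Yau category of any Jacobi-finite quiver with potential, and we construct all of its stability conditions. It follows that the Bridgeland--Smith correspondence with quadratic differentials accounts for the entire stability manifold. For unpunctured surfaces, whose Jacobian algebras are gentle, we prove that the stability manifold is connected.
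\end{abstract}

\maketitle

{\small\setcounter{tocdepth}{1}\tableofcontents}

\section*{Introduction}

A triangulated category usually contains many abelian categories from which it can be rebuilt. These are the hearts of its bounded t-structures, and Bridgeland's stability conditions \cite{Br1} organise them by means of a complex manifold. The $3$-Calabi--Yau categories of quivers with potential are a central source of examples. They underlie the categorification of cluster algebras \cite{Am,KY}, and for the quivers of triangulated surfaces Bridgeland and Smith \cite{BS} have described one component of the stability manifold by quadratic differentials.

Results of this kind are proved by starting at a known heart and tilting or deforming it. Such a method cannot detect t-structures or stability conditions which are out of reach of the starting point. Nor can one expect to find them by listing objects, since these categories are generally wild, even when the Jacobian algebra is gentle. In this article we obtain all of them, assuming only that the Jacobian algebra is finite dimensional.

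\subsubsection*{Main results}

Let $\Gamma$ be the complete Ginzburg dg algebra of a quiver with potential whose Jacobian algebra $\Lambda=H^0\Gamma$ is finite dimensional. Let $\sD$ be the derived category of dg $\Gamma$-modules with finite-dimensional total cohomology. Each torsion pair in $\md\Lambda$ gives a bounded t-structure on $\sD$ by Happel--Reiten--Smal\o\ tilting \cite{HRS}. Write $G$ for the group of autoequivalences of $\per\Gamma$ which act trivially on the cluster category $\per\Gamma/\sD$. It contains all spherical twists.

\begin{introtheorem}\label{thm:A}
Every bounded t-structure on $\sD$ is the image under an element of $G$ of the tilt of $\md\Lambda$ at a unique torsion pair. Thus there is a bijection
\[
\{\text{bounded t-structures on }\sD\}/G\ \longleftrightarrow\ \{\text{torsion pairs in }\md\Lambda\}.
\]
\end{introtheorem}

No finiteness condition is imposed on the heart, the algebra $\Lambda$ may be wild, and the quiver may have loops and $2$-cycles. The proof rests on one observation. If $\Gamma$ is truncated with respect to \emph{any} bounded t-structure whose aisle lies in the standard one, then the result is a silting object whose dg endomorphism algebra is again $\Gamma$.

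The \emph{principal component} of the stability manifold $\Stab(\sD)$ is the one containing the stability conditions with heart $\md\Lambda$. In Section~\ref{sec:stab} we attach a point $\sigma_Z$ of it to each central charge $Z$ satisfying an explicit inequality on $\Lambda$-modules.

\begin{introtheorem}\label{thm:B}
Every stability condition on $\sD$ is obtained from some $\sigma_Z$ by a rotation and an element of $G$. In particular, every connected component of $\Stab(\sD)$ is a translate of the principal component, and $\Stab(\sD)/\Aut(\sD)$ is connected.
\end{introtheorem}

What is left is to determine how large $G$ is. For a triangulated surface without punctures the Jacobian algebra is gentle \cite{ABCP}. We transfer the question to the perfect derived category of a slightly larger gentle algebra. There it is answered by the string combinatorics of Arnesen, Laking and Pauksztello \cite{ALP}, in the geometric form given in \cite{OPS,APS}.

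\begin{introtheorem}\label{thm:C}
Suppose $\Gamma$ comes from a triangulation of an unpunctured marked surface. Then silting mutation is transitive on the basic silting objects of $\per\Gamma$, Theorem~\ref{thm:A} holds with $G$ replaced by the group generated by spherical twists, and $\Stab(\sD)$ is connected.
\end{introtheorem}

For general quivers with potential, including those of punctured surfaces, we prove connectedness only modulo $G$. We do not know whether $\Stab(\sD)$ itself is always connected.

\subsubsection*{Applications and context}

\begin{itemize}
\item By Theorem~\ref{thm:B}, the Bridgeland--Smith moduli space of quadratic differentials is the quotient of the \emph{whole} stability manifold by the \emph{whole} autoequivalence group. This includes punctured and closed surfaces; see Section~\ref{sec:quad}. Keating, Smith and Wemyss \cite{KSW} record that connectedness of the stability manifold was not known for surface categories. For the partially wrapped Fukaya category of a fully stopped surface, which is a different and tame category, Takeda \cite{Ta} showed that all stability conditions arise from the construction in \cite{HKK}.
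\item For unpunctured surfaces, King and Qiu \cite{KQ2} proved that the principal component is simply connected. By Theorem~\ref{thm:C}, this is now a statement about $\Stab(\sD)$.
\item For hearts reachable by simple tilts, the quotient by spherical twists was identified with the cluster exchange graph by Keller and Nicol\'as; see \cite{Ke} and \cite{KQ1}. Theorem~\ref{thm:A} is a version of this for all bounded t-structures. Its proof adapts Amiot's fundamental domain \cite{Am}, see also \cite{IY}, to t-structures which need not come from silting objects.
\item To our knowledge, all t-structures or all stability conditions on $\sD$ had previously been determined only in discrete situations, such as Dynkin quivers \cite{AMY} and threefold flops \cite{HW}. Related results on discrete categories are in \cite{PSZ,QW}, and in Calabi--Yau dimension two in \cite{IUU,BDL}.
\end{itemize}

\section{Preliminaries and notation}\label{sec:prelim}

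We work over an algebraically closed field $\kk$. Modules are right modules, paths are composed from left to right, and $(-)^*$ on vector spaces is the $\kk$-dual. We fix a dg algebra $\Gamma$ and consider three categories:
\begin{itemize}
\item $\sK=\per\Gamma$, the perfect derived category;
\item $\sD$, the derived category of dg modules with finite-dimensional total cohomology;
\item $\sC=\sK/\sD$, the cluster category.
\end{itemize}
Our standing hypotheses, the second of which makes sense of $\sC$, are as follows.
\begin{enumerate}[label=(H\arabic*)]
\item $H^i\Gamma=0$ for $i>0$, and $\Lambda=H^0\Gamma$ is finite dimensional.
\item $\sD\subseteq\sK$.
\item There is a natural isomorphism $\Hom(X,Y)^*\cong\Hom(Y,X[3])$ for $X\in\sD$ and $Y\in\sK$.
\end{enumerate}
The complete Ginzburg dg algebra of a Jacobi-finite quiver with potential satisfies these hypotheses \cite{KY}. Nothing else about $\Gamma$ is used before Section~\ref{sec:quad}.

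We recall some consequences from \cite[Section 2]{Am}. Each $H^i\Gamma$ is finite dimensional. Hence for $X\in\sK$ the standard truncations satisfy $\tau^{>l}X\in\sD$ and $\tau^{\le l}X\in\sK$. The standard t-structure $(\sD^{\le0},\sD^{\ge1})$ on $\sD$ is bounded, with heart $\sH=\md\Lambda$. For $X,Y\in\sK$ we have
\begin{equation}\label{eq:tail}
\Hom(Y,\tau^{\le-l}X)=0\ \text{ for } l\gg0,\qquad
\Hom_{\sC}(X,Y)=\varinjlim_l\Hom(\tau^{\le-l}X,Y).
\end{equation}

An object $N$ of a triangulated category is \emph{silting} if it generates the category as a thick subcategory and $\Hom(N,N[i])=0$ for $i>0$. Write $N\ge N'$ if $\Hom(N,N'[i])=0$ for $i>0$. In a Hom-finite Krull--Schmidt category this is a partial order on isomorphism classes of basic silting objects. Its cover relations are the irreducible mutations, and if $N$ covers $N'$ then $N\ge N'\ge N[1]$; see \cite{AI}. By \emph{mutation} we always mean irreducible left or right mutation.

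\section{Bounded t-structures on $\sD$}\label{sec:tstr}

We write a t-structure as a pair $(\sU,\sV)$ with $\sU[1]\subseteq\sU$ and $\Hom(\sU,\sV)=0$, so that its heart is $\sU\cap\sV[1]$. It is determined by $\sU$. Throughout, \emph{aisle} means the aisle $\sU$ of a bounded t-structure on $\sD$. Since $\sH$ has finitely many simple objects, for every aisle there is an $m\ge0$ such that
\begin{equation}\label{eq:bounded}
\sD^{\le-m}\subseteq\sU\subseteq\sD^{\le m}.
\end{equation}

\subsection{Intermediate aisles}

\begin{definition}
An aisle $\sU$ is \emph{intermediate} if $\sD^{\le0}\subseteq\sU\subseteq\sD^{\le1}$.
\end{definition}

Intermediate aisles correspond bijectively to torsion pairs $(\sT,\sF)$ in $\sH$, via $\sT=H^1(\sU)$. The heart then has the torsion pair $(\sF,\sT[-1])$; see \cite{HRS,Wo}.

\begin{runningexample}
Take the Kronecker quiver $1\rightrightarrows2$ with zero potential. It comes from the annulus with one marked point on each boundary component, and $\Lambda$ is the Kronecker algebra. There are countably many functorially finite torsion classes, and their hearts are length categories. The remaining torsion classes are indexed by the subsets of $\mathbb P^1(\kk)$: one takes the preinjective modules together with the tubes in the subset. Their hearts are not length categories.
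\end{runningexample}

\subsection{The group $G$}

An object $X\in\sK$ lies in $\sD$ if and only if $\bigoplus_i\Hom(Y,X[i])$ is finite dimensional for all $Y\in\sK$. So every $\kk$-linear exact autoequivalence of $\sK$ preserves $\sD$ and acts on $\sC$.

\begin{definition}
Let $G$ be the group of isomorphism classes of $\kk$-linear exact autoequivalences of $\sK$ whose induced functor on $\sC$ is isomorphic to the identity.
\end{definition}

For example, the twist in a spherical object $S\in\sD$ sends $X$ to the cone of the evaluation map $\RHom(S,X)\otimes S\to X$. The source of this map lies in $\sD$, so the twist belongs to $G$.

\subsection{The main theorem}

Theorem~\ref{thm:A} can now be stated as follows.

\begin{theorem}\label{thm:main}
Every $G$-orbit of aisles contains exactly one intermediate aisle.
\end{theorem}

\section{Proof of the main theorem}\label{sec:proof}

We first extend t-structures from $\sD$ to $\sK$, so that $\Gamma$ can be truncated. We then compute the endomorphisms of the truncation and show that it generates $\sK$.

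\subsection{Extending a t-structure to $\sK$}

Given a bounded t-structure $(\sU,\sV)$ on $\sD$, set
\[
\hU=\{X\in\sK\mid\Hom(X,\sV)=0\},\qquad
\sW(\sU)=\{X\in\hU\mid\Hom(X,\sU[2])=0\}.
\]
For the standard t-structure, $\sW(\sU)$ is Amiot's fundamental domain. The construction commutes with autoequivalences of $\sK$. Since $\Hom(\Gamma,-)=H^0$, we have
\begin{equation}\label{eq:inter}
\Gamma\in\sW(\sU)\iff\sU\text{ is intermediate}.
\end{equation}

\begin{lemma}\label{lem:extend}
Let $(\sU,\sV)$ be a bounded t-structure on $\sD$.
\begin{enumerate}[label=(\arabic*)]
\item Each $X\in\sK$ lies in a triangle $X'\to X\to X''\to X'[1]$ with $X'\in\hU$ and $X''\in\sV$. If $\sU\subseteq\sD^{\le0}$ and $H^iX=0$ for $i>0$, then $X''\in\sD^{\le0}$.
\item If $X,Y\in\sW(\sU)$, then $\Hom(Y,X[j])=0$ for $j\ge2$.
\item The functor $\sW(\sU)\to\sC$ is fully faithful.
\end{enumerate}
\end{lemma}

\begin{proof}
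Take $m$ as in \eqref{eq:bounded}. Then $\sV\subseteq\sD^{>-m}$, so $\tau^{\le-l}X\in\hU$ for all $X\in\sK$ and $l\ge m$.

(1) Choose a triangle $A\to\tau^{>-m}X\to X''\to A[1]$ with $A\in\sU$ and $X''\in\sV$. The fibre $X'$ of the composite $X\to X''$ is an extension of $A$ by $\tau^{\le-m}X$, so it lies in $\hU$. The last assertion is read off from the chosen triangle.

For the other parts, let $X\in\hU$ and $l\ge m$. The object $\tau^{>-l}X$ is the cone of a map in $\hU$, so it lies in $\hU\cap\sD=\sU$. Hence for $Y\in\sW(\sU)$ we have
\begin{equation}\label{eq:vanish}
\Hom(Y,(\tau^{>-l}X)[j])=0\quad\text{for }j\ge2.
\end{equation}
Together with the first formula in \eqref{eq:tail}, this gives (2).

(3) By (H3) and \eqref{eq:vanish}, both $\Hom(\tau^{>-l}X,Y)$ and $\Hom(\tau^{>-l}X,Y[1])$ vanish. So $\Hom(X,Y)\to\Hom(\tau^{\le-l}X,Y)$ is bijective. Now use the second formula in \eqref{eq:tail}.
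\end{proof}

\subsection{Truncating the free module}

In this subsection $\sU$ is an aisle contained in $\sD^{\le0}$. Lemma~\ref{lem:extend}(1) gives a triangle
\begin{equation}\label{eq:trunc}
M\xrightarrow{\ f\ }\Gamma\longrightarrow L\longrightarrow M[1],\qquad M\in\hU,\quad L\in\sV\cap\sD^{\le0}.
\end{equation}

\begin{example}
In the Running Example, let $S$ be a simple module and let $\sU$ consist of the $X\in\sD^{\le0}$ with $\Hom(X,S)=0$. Then $L=S$, and $M$ is the image of $\Gamma$ under the inverse twist in $S$. If instead $\sU=\sD^{\le-1}$, then $L=\Lambda$ and $M=\tau^{\le-1}\Gamma$.
\end{example}

\begin{lemma}\label{lem:endo}
We have $M\in\sW(\sU)$ and $\Hom(M,M[j])=0$ for $j>0$. For $j\le0$ the maps
\[
\Hom(M,M[j])\xrightarrow{\ f_*\ }\Hom(M,\Gamma[j])\xleftarrow{\ f^*\ }\Hom(\Gamma,\Gamma[j])
\]
are bijective.
\end{lemma}

\begin{proof}
Let $A\in\sU$. Then $\Hom(\Gamma,A[2])=H^2A=0$, and $\Hom(L[-1],A[2])\cong\Hom(A,L)^*=0$ by (H3). Hence $\Hom(M,A[2])=0$, so $M\in\sW(\sU)$. By Lemma~\ref{lem:extend}(2), $\Hom(M,M[j])=0$ for $j\ge2$.

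For $i\le0$ we have $L[i]\in\sV$, so $\Hom(M,L[i])=0$. Therefore $f_*$ is bijective for $j\le0$ and injective for $j=1$. For $i\le2$ we have $\Hom(L,\Gamma[i])\cong(H^{3-i}L)^*=0$. Therefore $f^*$ is bijective for $j\le1$. In particular $\Hom(M,M[1])$ embeds in $H^1\Gamma=0$.
\end{proof}

\begin{proposition}\label{prop:key}
There is a $\Phi\in G$ with $\Phi\Gamma\cong M$. The aisle $\Phi^{-1}\sU$ is intermediate.
\end{proposition}

\begin{proof}
\emph{Step 1: construction of $\Phi$.} Represent $M$ by a cofibrant dg module. After adding a contractible summand, we may represent $f$ by a surjective map of dg modules. Writing $\mathcal Hom$ and $\mathcal End$ for complexes of homomorphisms, form the dg algebra
\[
E=\{(\alpha,x)\in\mathcal End_\Gamma(M)\times\Gamma\mid f\circ\alpha=x\cdot f\}.
\]
Then $f$ is a map of dg $E$-$\Gamma$-bimodules. Since $f$ splits as a map of graded modules, there is an exact sequence of complexes
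\[
0\longrightarrow E\longrightarrow\mathcal End_\Gamma(M)\oplus\Gamma\longrightarrow\mathcal Hom_\Gamma(M,\Gamma)\longrightarrow0.
\]
By Lemma~\ref{lem:endo}, the two projections from $E$ are bijective on $H^j$ for $j\le0$, and their targets have no positive cohomology. So the dg subalgebra $E'=\tau^{\le0}E$ maps quasi-isomorphically to both $\mathcal End_\Gamma(M)$ and $\Gamma$.

For a dg $\Gamma$-module $X$, regarded as an $E'$-module, put $\Phi X=X\Lten_{E'}M$. Then $\Phi\Gamma\cong M$, and $\Phi$ restricts to an equivalence $\sK\to\thick(M)$. The map $f$ induces a natural transformation
\[
\Phi X\longrightarrow X\Lten_{E'}\Gamma\cong X.
\]
Its cone is $L$ when $X=\Gamma$, so its cone lies in $\sD$ for every $X\in\sK$. It follows that $\Phi\sD\subseteq\sD$, and that the functor induced by $\Phi$ on $\sC$ is isomorphic to the identity.

\emph{Step 2: $\Phi$ is an autoequivalence of $\sK$.} On the unbounded derived category, $\Phi$ has a right adjoint $\Psi$ with $H^i\Psi X=\Hom(M,X[i])$. Since $M$ is perfect, $\Psi\sD\subseteq\sD$. Since $\Phi$ is fully faithful on $\sK$, we have $\Psi\Phi\cong\mathrm{id}$ on $\sD$. Thus $\Psi$ acts surjectively on $K_0(\sD)$. This is a free abelian group of finite rank, so $\Psi$ also acts injectively. In particular $\Psi S\neq0$ for every simple $\Lambda$-module $S$.

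Complete the counit to a triangle $\Phi\Psi S\to S\to S'\to\Phi\Psi S[1]$. Then $\Psi S'=0$, so (H3) gives
\[
\Hom(S',\Phi\Psi S[1])\cong\Hom(\Phi\Psi S,S'[2])^*=0.
\]
The triangle therefore splits. As $S$ is indecomposable and $\Phi\Psi S\ne0$, we obtain $S\cong\Phi\Psi S$. So $\thick(M)$ contains all simple modules. It then contains $L$, and by \eqref{eq:trunc} it contains $\Gamma$. Hence $\thick(M)=\sK$ and $\Phi\in G$.

Finally, $M\in\sW(\sU)$ gives $\Gamma\in\sW(\Phi^{-1}\sU)$, and \eqref{eq:inter} applies.
\end{proof}

\subsection{Existence and uniqueness}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\sU$ be any aisle, and take $m$ as in \eqref{eq:bounded}. Proposition~\ref{prop:key}, applied to the aisle $\sD^{\le-m}$, gives $\Theta\in G$ with $\Theta\sD^{\le0}\subseteq\sD^{\le-m}$. Then $\Theta\sU\subseteq\Theta\sD^{\le m}\subseteq\sD^{\le0}$. A second application, this time to $\Theta\sU$, produces an intermediate aisle in the orbit of $\sU$.

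Now suppose that $\Phi\in G$ and that both $\sU$ and $\Phi\sU$ are intermediate. By \eqref{eq:inter}, both $\Gamma$ and $\Phi\Gamma$ lie in $\sW(\Phi\sU)$. By the definition of $G$ there is an isomorphism $\theta\colon\Gamma\to\Phi\Gamma$ in $\sC$ with $\theta\circ x=\Phi(x)\circ\theta$ for all $x\in\End(\Gamma)=\Lambda$. By Lemma~\ref{lem:extend}(3), it lifts to an isomorphism in $\sK$ with the same property. Consequently there are isomorphisms of $\Lambda$-modules
\[
H^1\Phi X\cong\Hom(\Phi\Gamma,\Phi X[1])\cong H^1X
\]
for all $X\in\sD$. So $\sU$ and $\Phi\sU$ have the same torsion class, and they are equal.
\end{proof}

\section{Stability conditions on $\sD$}\label{sec:stab}

\subsection{Conventions}

A stability condition $\sigma=(Z,\cP)$ consists of a central charge $Z\colon K_0(\sD)\to\mathbb C$ and a compatible slicing. Equivalently, $Z$ is a stability function with the Harder--Narasimhan property on the heart $\cP(0,1]$; see \cite{Br1}. As in \cite{BS}, we require the \emph{support property}: for a fixed norm on $K_0(\sD)\otimes\mathbb R$ there is a \emph{support constant} $\kappa>0$ such that $|Z(X)|\ge\kappa\|X\|$ for all semistable $X$. A \emph{rotation} adds a constant to all phases and rotates $Z$ accordingly. Rotations preserve each component of $\Stab(\sD)$.

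We use Bridgeland's deformation theorem in the following form; see \cite[Theorem 7.1]{Br1} and \cite[Section 4]{Br2}. Suppose $\sigma$ has support constant $\kappa$, that $0<\eta<1/8$, and that $\|Z'-Z\|<\kappa\sin\pi\eta$. Then there is a stability condition $(Z',\cP')$ whose slicing has distance less than $\eta$ from $\cP$. We also need the following known supplement; compare \cite{Ba}.

\begin{lemma}\label{lem:sameheart}
If in this situation $\im Z'=\im Z$, then $\cP'(0,1]=\cP(0,1]$.
\end{lemma}

\begin{proof}
By symmetry it suffices to show that $\cP(\le0)\subseteq\cP'(\le0)$. Suppose $B\in\cP(\varphi)$ with $\varphi\le0$ does not lie in $\cP'(\le0)$. Then $\varphi>-\eta$, and there is a triangle $B_1\to B\to B_2\to B_1[1]$ with $0\ne B_1\in\cP'(0,\eta)$ and $B_2\in\cP'(-2\eta,0]$. All three objects lie in the abelian category $\cP(-\frac12,\frac12]$, where $B_1$ is a subobject of the semistable object $B$. Hence $\im Z(B_1)\le0$. This contradicts $\im Z'(B_1)>0$.
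\end{proof}

\subsection{Admissible central charges}

Let $\ell\colon K_0(\sD)\to\mathbb Z$ be the homomorphism which sends an object of $\sH$ to its length. We use the $1$-norm in the basis of simple modules, so $\|X\|=\ell(X)$ for $X\in\sH$. Any homomorphism $Z\colon K_0(\sD)\to\mathbb C$ determines a torsion pair in the length category $\sH$:
\begin{align*}
\sT_Z&=\{X\mid\im Z(Y)>0\text{ for all non-zero quotients $Y$ of }X\},\\
\sF_Z&=\{X\mid\im Z(Y)\le0\text{ for all subobjects $Y$ of }X\}.
\end{align*}
Let $\sA_Z$ be the tilted heart with torsion pair $(\sF_Z[1],\sT_Z)$.

\begin{definition}
We call $Z$ \emph{admissible} if there are constants $c,C>0$ such that
\begin{equation}\label{eq:adm}
\re Z(X)+C\,|\im Z(X)|\ \ge\ c\,\ell(X)\qquad\text{for all }X\in\sT_Z\cup\sF_Z.
\end{equation}
\end{definition}

\begin{proposition}\label{prop:adm}
The assignment $Z\mapsto\sigma_Z=(Z,\sA_Z)$ is a bijection from the admissible central charges to the stability conditions $(Z,\cP)$ with $\sH\subseteq\cP(-1,1)$. Every $\sigma_Z$ lies in the principal component.
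\end{proposition}

\begin{proof}
\emph{Step 1: necessity.} Let $(Z,\cP)$ be a stability condition with $\sH\subseteq\cP(-1,1)$. Then $\cP(0,1]$ is the tilt of $\sH$ at the torsion pair $\sT=\sH\cap\cP(0,1]$, $\sF=\sH\cap\cP(-1,0]$. The function $\im Z$ is positive on non-zero objects of $\sT$ and non-positive on $\sF$. So $\sT\subseteq\sT_Z$ and $\sF\subseteq\sF_Z$. The two torsion pairs therefore agree, and $\cP(0,1]=\sA_Z$.

As $\sH$ has finitely many simple objects, $\sH\subseteq\cP[-1+\epsilon,1-\epsilon]$ for some $\epsilon>0$. Choose $C>0$ such that $\re z+C|\im z|\ge|z|/2$ whenever $|\arg z|\le\pi(1-\epsilon)$. For $X\in\sT_Z\cup\sF_Z$, the left-hand side of \eqref{eq:adm} is additive over the Harder--Narasimhan factors $X_i$ of $X$. It is thus at least $\frac\kappa2\sum\|X_i\|\ge\frac\kappa2\ell(X)$. So $Z$ is admissible.

\emph{Step 2: a uniform estimate.} Conversely, let $Z$ be admissible, and put $Z_t=Z+t\ell$ for $t\ge0$. All $Z_t$ give the same torsion pair and satisfy \eqref{eq:adm} with the same constants. Define $\epsilon\in(0,\frac12)$ by $\cot\pi\epsilon=C$. Let $T\in\sT_Z$ and $F\in\sF_Z$ be non-zero. By \eqref{eq:adm}, their phases $\varphi_t$ with respect to $Z_t$ satisfy
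\[
0<\varphi_t(T)\le1-\epsilon,\qquad\epsilon\le\varphi_t(F[1])\le1.
\]
Moreover $|Z_t(X)|\ge c'\|X\|$ for $X=T$ and $X=F$, where $c'=c/(1+C)$. In particular $Z_t$ is a stability function on $\sA_Z$.

Let $X\in\sA_Z$ be $Z_t$-semistable, with torsion sequence $0\to F[1]\to X\to T\to0$. If $F$ and $T$ are both non-zero, then
\[
\epsilon\le\varphi_t(F[1])\le\varphi_t(T)\le1-\epsilon,
\]
and so
\[
|Z_t(X)|\ge\im Z_t(F[1])+\im Z_t(T)\ge\sin(\pi\epsilon)\big(|Z_t(F)|+|Z_t(T)|\big)\ge c'\sin(\pi\epsilon)\|X\|.
\]
The resulting bound also holds if $F$ or $T$ is zero. So $\kappa_0=c'\sin\pi\epsilon$ serves as a support constant for all $t\ge0$.

\emph{Step 3: deformation.} Let $I$ be the set of $t\ge0$ for which $(Z_t,\sA_Z)$ is a stability condition. For large $t$, the function $\re Z_t$ is positive on the simple modules. There is then a stability condition with central charge $Z_t$ and $\cP(-\frac12,\frac12]=\sH$. It is a rotation of one with heart $\sH$, so it lies in the principal component. By Step 1 it equals $(Z_t,\sA_Z)$. Thus $I$ contains all large $t$.

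Let $t\in I$, $t'\ge0$ and $0<\eta<1/8$, and suppose $|t'-t|<\kappa_0\sin\pi\eta$. The deformation theorem and Lemma~\ref{lem:sameheart} show that $t'\in I$, and that the two slicings have distance less than $\eta$. Since $\kappa_0$ does not depend on $t$, it follows that $I=[0,\infty)$ and that $t\mapsto(Z_t,\sA_Z)$ is continuous. So $\sigma_Z$ is a stability condition in the principal component.

Its slicing satisfies $\sH\subseteq\cP(-1,1]$. Furthermore $\cP(1)\subseteq\sF_Z[1]$, so $\Hom(\cP(1),\sH)=0$. Hence $\sH\subseteq\cP(-1,1)$.
\end{proof}

The proof used only that $\sH$ is a bounded heart which is a length category with finitely many simple objects. For any such heart $\sH'$, the stability conditions with heart $\sH'$ form a connected set, which we call the \emph{chamber} of $\sH'$.

\begin{corollary}\label{cor:two}
Let $\sH'$ be such a heart, and let $\sigma=(Z,\cP)$ satisfy $\sH'\subseteq\cP(0,2]$. Then a rotation of $\sigma$ is one of the stability conditions which Proposition~\ref{prop:adm} attaches to $\sH'$. In particular, $\sigma$ lies in the same component as the chamber of $\sH'$.
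\end{corollary}

\begin{proof}
Considering the simple objects shows that $\sH'\subseteq\cP(2\epsilon,2]$ for some $\epsilon>0$. Subtract $1+\epsilon$ from all phases.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $(Z,\cP)$ be a stability condition. By Theorem~\ref{thm:main}, after applying an element of $G$ we may assume that the aisle $\cP(>0)$ is intermediate. Then $\sH\subseteq\cP(>0)$ and $\sH[-2]\subseteq\cP(\le0)$. So $\sH\subseteq\cP(0,2]$, and Corollary~\ref{cor:two} applies.
\end{proof}

\section{Application: Quadratic differentials}\label{sec:quad}

Let $(\bS,\bM)$ be a marked bordered surface which is amenable in the sense of \cite{BS}. This excludes the closed surfaces with a single puncture and finitely many small surfaces. Let $\sD$ be the category associated with the Labardini-Fragoso quiver with potential of a triangulation. Write $\Stab_\triangle(\sD)$ for the principal component, and $\Aut_\triangle(\sD)$ for the group of autoequivalences which preserve it, modulo those acting trivially on it. The main theorem of Bridgeland and Smith is an isomorphism
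\[
\Stab_\triangle(\sD)/\Aut_\triangle(\sD)\cong\Quad_\heartsuit(\bS,\bM)
\]
with their moduli space of meromorphic quadratic differentials associated with $(\bS,\bM)$.

\begin{theorem}
Every stability condition on $\sD$ is carried by an autoequivalence to one which is defined by a quadratic differential. There is an isomorphism of coarse quotient spaces
\[
\Stab(\sD)/\Aut(\sD)\cong\Quad_\heartsuit(\bS,\bM).
\]
\end{theorem}

\begin{proof}
The Jacobian algebra is finite dimensional, by \cite{LF} if $\partial\bS\ne\emptyset$ and by \cite{La} if $\bS$ is closed. By Theorem~\ref{thm:B}, the group $\Aut(\sD)$ permutes the components of $\Stab(\sD)$ transitively. The quotient is therefore the quotient of the principal component by its stabiliser.
\end{proof}

\section{Application: Gentle surface algebras}\label{sec:gentle}

In this section we prove Theorem~\ref{thm:C}. Let $\bS$ be a compact connected oriented surface with non-empty boundary, and let $\bM\subset\partial\bS$ be a finite set meeting every boundary component. Fix a triangulation $T$ with at least two triangles. Its \emph{edges} are the interior arcs and the boundary segments.

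\subsection{Adding the boundary segments}

Let $\widetilde Q$ be the quiver with a vertex for each edge of $T$ and an oriented $3$-cycle
\[
e\xrightarrow{\ a\ }e'\xrightarrow{\ b\ }e''\xrightarrow{\ c\ }e
\]
for each triangle $\Delta$, oriented using the orientation of $\bS$. Given $\Delta$ and its side $e$, we always label the remaining data in this way, adding a subscript $\Delta$ if necessary. The \emph{relative Ginzburg algebra} $\tG$ is the dg path algebra with the following generators:
\begin{itemize}
\item the arrows $a$ of $\widetilde Q$, of degree $0$;
\item reversed arrows $a^*$, of degree $-1$, with $da^*=bc$;
\item a loop $t_e$ of degree $-2$ at each interior arc $e$, with $dt_e=\sum_{\Delta\ni e}u_{\Delta,e}$, where $u_{\Delta,e}=aa^*-c^*c$.
\end{itemize}
The differential preserves the \emph{weight} grading, in which $a$, $a^*$ and $t_e$ have weights $1$, $2$ and $3$. The algebra $\tL=H^0\tG$ is obtained from $\kk\widetilde Q$ by killing the paths of length two within a triangle. It is a finite-dimensional gentle algebra.

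Let $\varepsilon$ be the sum of the idempotents at the boundary segments, and put $P=\varepsilon\tG$. The quotient $\tG/\tG\varepsilon\tG$ is the Ginzburg algebra of $T$. Its completion $\Gamma$ has finite-dimensional cohomology in each degree, and this cohomology is the product of its weight components. So completion is a quasi-isomorphism, and we identify the two.

The cohomology of $\tG$ was computed by Christ \cite{Ch}. We give a direct proof, since we need the bimodule structure with its signs.

\begin{lemma}\label{lem:cohom}
There is an automorphism $\nu$ of $\tL$ which multiplies each arrow by a sign, with product $-1$ around each triangle, such that for all $i\ge0$ the $\tL$-bimodule $H^{-i}\tG$ is isomorphic to $\tL$ with its left action twisted by $\nu^i$.
\end{lemma}

\begin{proof}
Each $u_{\Delta,e}$ is a cycle. For every edge $e$ choose an adjacent triangle $\Delta$ and put $u_e=u_{\Delta,e}$. Let $u=\sum_eu_e$. If $e$ is interior, the other choice of triangle changes the class of $u_e$ by a sign. Within one triangle,
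\[
u_{\Delta,e}\,a+a\,u_{\Delta,e'}=abb^*-c^*ca=d(c^*b^*).
\]
Hence $xu=u\,\nu(x)$ in cohomology for all $x\in\tL$, with $\nu$ as in the statement. Let $I\simeq\tau^{\le-1}\tG$ be the kernel of $\tG\to\tL$. It remains to show that left multiplication by $u$ is a quasi-isomorphism $\tG[1]\to I$.

Let $R$ be the span of the vertices, so that $R=\tG/\tG_+$. The ideal $\tG_+$ is semi-free as a left module, with basis the generators of $\tG$. Thus $X\Lten_{\tG}R$ is the cone of $X\otimes_{\tG}\tG_+\to X$. For $X=\tL$, its component at the vertex $e$ is the complex
\[
\tL e\xrightarrow{\ (\cdot a_\Delta)\ }\bigoplus_{\Delta\ni e}\tL e'_\Delta\xrightarrow{\ \cdot b_\Delta\ }\bigoplus_{\Delta\ni e}\tL e''_\Delta\xrightarrow{\ (\cdot c_\Delta)\ }\tL e
\]
in degrees $-3,\dots,0$. The first term is omitted if $e$ is a boundary segment.

The kernel of $\cdot c$ is $\tL b$, and the kernel of $\cdot b$ is $\tL a$. If $e$ is a boundary segment then $\tL a=\kk a$. If $e$ is interior, the first map sends $e$ to $(a_\Delta)_\Delta$, and it sends the non-trivial paths in $\tL e$ bijectively to the paths of length at least two in $\bigoplus_\Delta\tL a_\Delta$. In both cases the cohomology is one dimensional in degrees $0$ and $-2$, and zero elsewhere. In degree $-2$ it is spanned by $a\otimes a^*$ for the chosen triangle, which is the image of $u_e\in\tG_+$.

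The long exact sequence of $0\to I\to\tG\to\tL\to0$ now shows that the cohomology of $I\Lten_{\tG}R$ has the classes $u_e$ as a basis. So the cone $X$ of $u\colon\tG[1]\to I$ satisfies $X\Lten_{\tG}R=0$. If $X$ had non-zero cohomology, consider the lowest weight in which it occurs. In that weight $X\otimes_{\tG}\tG_+$ is acyclic, so $X\Lten_{\tG}R$ is not. Hence $X$ is acyclic.
\end{proof}

In particular, $\per\tG$ is Hom-finite and Krull--Schmidt. Deleting vertices from a cofibrant dg path algebra computes the Verdier quotient, so $\per\tG/\thick(P)\simeq\per\Gamma$; see \cite{KaY}. No idempotent completion is needed here, since the quotient has a silting object whose additive closure is idempotent complete \cite{IY}. Silting reduction \cite[Section 3]{IY} then gives an isomorphism of posets
\begin{equation}\label{eq:reduction}
\{\text{basic silting objects of $\per\tG$ with summand }P\}\cong\{\text{basic silting objects of }\per\Gamma\}.
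\end{equation}

\subsection{Reduction to the gentle algebra}

For $N\in\per\tG$ write $\overline N=N\Lten_{\tG}\tL\in\per\tL$. By Lemma~\ref{lem:cohom}, this functor behaves like reduction modulo $u$. Comparing silting objects modulo a central element is an idea of Eisele \cite{Ei} and Gnedin \cite{Gn}. Our element has degree $-1$ and is central only up to $\nu$, so we deal with $\nu$ first.

\begin{lemma}\label{lem:torus}
If $N\in\per\tG$ is a basic silting object, then $\overline N$ is isomorphic to its twist by $\nu$.
\end{lemma}

\begin{proof}
Let $A$ be the group of families of non-zero scalars $(\lambda_a)$, indexed by the arrows of $\widetilde Q$, whose product $\mu$ around a triangle is the same for all triangles. This is a connected algebraic torus. It acts on $\tG$ by $a\mapsto\lambda_aa$, $a^*\mapsto\mu\lambda_a^{-1}a^*$ and $t_e\mapsto\mu t_e$, and one of its elements induces $\nu$. So it suffices to show that $N$ is isomorphic to its twist $N_g$ for all $g\in A$.

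Twisting $N\otimes\kk[A]$ by the universal automorphism gives a perfect $\tG\otimes\kk[A]$-module $\mathbf N$. The complex $\RHom_{\tG}(N,\mathbf N)$ of $\kk[A]$-modules is bounded above with finitely generated cohomology, and its derived fibre at $g$ is $\RHom(N,N_g)$. By Nakayama's lemma, the set $O$ of all $g$ with $N\ge N_g$ is open. It contains the identity. For $g\in O\cap O^{-1}$ we have $N\ge N_g\ge N$, so $N_g\cong N$. The stabiliser of $N$ is thus an open subgroup of $A$, and hence equals $A$.
\end{proof}

\begin{proposition}\label{prop:reduce}
The assignment $N\mapsto\overline N$ is an injection from the basic silting objects of $\per\tG$ to those of $\per\tL$, and it commutes with mutation.
\end{proposition}

\begin{proof}
Let $N$ and $N'$ be basic silting objects. Let $r\ge0$ be minimal such that $\Hom(\overline N,\overline{N'}[j])=0$ for all $j>r$. Filter the bimodule $\tau^{\le-1}\tG$ by its truncations and tensor with $N'$. By Lemmas~\ref{lem:cohom} and \ref{lem:torus}, the successive cones are the objects $\overline{N'}[i]$ for $i\ge1$. By adjunction,
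\[
\Hom_{\tG}(N,\overline{N'}[j])=\Hom_{\tL}(\overline N,\overline{N'}[j]).
\]
Since $N$ is perfect, it has no maps to modules whose cohomology lies in sufficiently negative degrees. It follows that $\Hom(N,(N'\Lten_{\tG}\tau^{\le-1}\tG)[j])=0$ for $j\ge r$. Therefore
\[
\Hom(N,N'[j])\xrightarrow{\ \sim\ }\Hom(\overline N,\overline{N'}[j])\qquad\text{for }j\ge r.
\]
By minimality of $r$, we have $N\ge N'$ if and only if $r=0$.

Taking $N'=N$ shows that $\overline N$ has no positive self-extensions and that $\End(N)\cong\End(\overline N)$. As $N$ generates $\tG$, the object $\overline N$ generates $\tL$. So $\overline N$ is a basic silting object. The isomorphism of endomorphism algebras matches the minimal approximations which define mutations. Finally, $\overline N\cong\overline{N'}$ implies $N\ge N'\ge N$, so $N\cong N'$.
\end{proof}

\subsection{Silting complexes and triangulations}

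Let $\Omega$ consist of one point in the interior of each triangle of $T$. The geometric model of $\per\tL$ is the surface $\bS\setminus\Omega$, with marked points $\bM$ and a line field. We recall the facts about it that we need.

\begin{enumerate}[label=(S\arabic*)]
\item String complexes correspond to graded arcs in $\bS\setminus\Omega$ with endpoints in $\bM$, and the indecomposable projective modules correspond to the edges of $T$ \cite{OPS}. Each end of a graded arc has an \emph{end degree}, the cohomological degree of the projective at that end of the homotopy string. The difference between the two end degrees of an oriented arc $\gamma$ is its winding number $w(\gamma)$.
\item The summands of a basic silting complex are graded arcs which form an admissible dissection \cite{APS}. When the boundary segments are among these arcs, this means that they cut $\bS$ into polygons, each containing exactly one point of $\Omega$.
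\item Each corner of such a polygon gives a non-zero morphism, one of the basis maps of \cite{ALP}, whose degree is the difference of the two end degrees there \cite{OPS}. If the polygon has $k$ corners, of degrees $d_1,\dots,d_k$, then $k-\sum d_i$ is the winding number of a suitably oriented loop around its point of $\Omega$ \cite{LP}. Computing with $T$ shows that this number is $3$.
\item Suppose that all polygons are triangles and all corners have degree $0$. Then the left and right mutations at an interior arc $\gamma$ are its two \emph{flips}. These slide both endpoints of $\gamma$ along the sides of the surrounding quadrilateral, either both clockwise or both anticlockwise, without crossing $\Omega$ \cite{CS}; see also \cite{CPS}.
\end{enumerate}

\begin{lemma}\label{lem:triang}
The arcs of a basic silting complex with summand $\overline P$ form a triangulation of $\bS$ with one point of $\Omega$ in each triangle. All their end degrees are zero.
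\end{lemma}

\begin{proof}
Since the complex is silting, every corner has degree at most $0$. By (S3) each polygon has $k=3+\sum d_i\le3$ sides. The dissection has as many arcs as $T$ has edges, so the total number of sides is $3|\Omega|$. Hence each polygon is a triangle and each corner has degree $0$. So all end degrees at a given marked point agree. Those of the boundary segments are zero.
\end{proof}

The braid group $B$ of $|\Omega|$ points on $\bS$ acts on isotopy classes of such triangulations of $\bS\setminus\Omega$, compatibly with flips. The sum of the strands of a braid $\beta$ is a class $[\beta]\in H_1(\bS)$. Let $B_0\subseteq B$ be the subgroup generated by the half twists in all embedded paths joining two points of $\Omega$. Qiu \cite{Q1} proved that $B_0$ is generated by the half twists in the paths dual to the interior arcs of $T$. Each of these acts on $T$ as two consecutive flips at the corresponding arc; see also \cite[Section 3]{KQ2}. The next lemma is known; compare the Abel--Jacobi map of \cite{Q2}.

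\begin{lemma}\label{lem:braid}
The kernel of $B\to H_1(\bS)$, $\beta\mapsto[\beta]$, is $B_0$.
\end{lemma}

\begin{proof}
The subgroup $B_0$ is normal and lies in the kernel. Put $n=|\Omega|\ge2$. By general position, killing the squares of the half twists gives the quotient $\pi_1(\bS)^n\rtimes\mathfrak S_n$ of $B$. Killing $\mathfrak S_n$ identifies the $n$ commuting factors with one another, which leaves $H_1(\bS)$.
\end{proof}

\begin{proposition}\label{prop:conn}
Every basic silting complex over $\tL$ with summand $\overline P$ is connected to $\tL$ by mutations which keep $\overline P$ fixed.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:triang} and (S4), such a complex is determined by its triangulation, and every flip is realised by a mutation. After forgetting $\Omega$, any two triangulations of $(\bS,\bM)$ are related by flips \cite{Ha}. So we may assume that our triangulation is isotopic to $T$ in $\bS$. It is then $\beta T$ for some $\beta\in B$.

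Moving an oriented arc across a point of $\Omega$ changes its winding number by $\pm1$. Indeed, a small loop around a point of $\Omega$ has winding number $3$, while a similarly oriented loop around a regular point has winding number $2$. The sign depends only on the direction of the crossing. Hence, for every interior arc $\gamma$ of $T$,
\[
w(\beta\gamma)-w(\gamma)=\pm[\beta]\cdot\gamma,
\]
where the right-hand side is an algebraic intersection number. Both winding numbers vanish by Lemma~\ref{lem:triang}. The arcs of $T$ span $H_1(\bS,\partial\bS)$, so $[\beta]=0$ by Lefschetz duality. By Lemma~\ref{lem:braid}, $\beta$ lies in $B_0$. By Qiu's theorem, $\beta T$ is connected to $T$ by flips.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:C}}

\emph{Silting objects.} Lift a basic silting object of $\per\Gamma$ along \eqref{eq:reduction} to $N\in\per\tG$. By Propositions~\ref{prop:reduce} and \ref{prop:conn}, a sequence of mutations fixing $P$ takes $N$ to an object $N'$ with $\overline{N'}\cong\tL$. By injectivity, $N'\cong\tG$. The isomorphism \eqref{eq:reduction} takes these mutations to cover relations, and hence to mutations in $\per\Gamma$. This proves transitivity.

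\smallskip
\emph{Stability conditions.} Each basic silting object $N\in\per\Gamma$ determines a bounded heart $\sH_N\simeq\md\End(N)$ in $\sD$, namely the standard heart for its dg endomorphism algebra. Suppose $N\ge N'\ge N[1]$, and let $(Z,\cP)$ have heart $\sH_N$. Then $\sH_{N'}\subseteq\cP(0,2]$, so by Corollary~\ref{cor:two} the chambers of $\sH_N$ and $\sH_{N'}$ lie in one component. By transitivity, the principal component contains the chamber of every $\sH_N$. By Theorem~\ref{thm:B}, each component contains the chamber of $\Phi\sH=\sH_{\Phi\Gamma}$ for some $\Phi\in G$. So there is only one component.

\smallskip
\emph{Spherical twists.} Let $G_0\subseteq G$ be the subgroup generated by the spherical twists. Mutations of silting objects correspond to tilts of their hearts at simple objects. Every heart obtained from $\sH$ in this way is the standard heart for the Ginzburg algebra of a triangulation \cite{KY,LF}. Its quiver has no loops, so each simple object $S$ is spherical. The two tilts at $S$ then differ by the twist in $S$ \cite[Section 7]{BS}.

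Let $\sU$ be an intermediate aisle whose heart is a length category with spherical simple objects, and let $S$ be one of them. Then $S$ lies in $\sF$ or in $\sT[-1]$. In the first case, the tilt which adjoins $S[-1]$ to $\sU$ is intermediate. In the second case, the tilt $\{X\in\sU\mid\Hom(X,S)=0\}$ is intermediate. In either case both tilts at $S$ lie in the $G_0$-orbit of an intermediate aisle. By induction and transitivity, the same holds for the aisle of every silting object.

Now let $\Phi\in G$. We have shown that $\Theta\Phi\sD^{\le0}$ is intermediate for some $\Theta\in G_0$. By the uniqueness in Theorem~\ref{thm:main}, it equals $\sD^{\le0}$. So $\Theta\Phi$ preserves the set of intermediate aisles, and by uniqueness again it fixes each of them. Hence $\Phi\sU=\Theta^{-1}\sU$ for every intermediate aisle $\sU$. The groups $G$ and $G_0$ therefore have the same orbits on aisles.\qed

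\end{document}
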